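\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\cube}[1]{\langle #1\rangle}

\begin{document}
\title[Exact dimension and Lyapunov dimension]{Exact dimension and Lyapunov dimension of dynamical stationary measures}
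\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the stable and unstable flags of any random walk on $\SL_d(\R)$ with finite first moment have exact dimensional distributions, with no discreteness or entropy assumption. If the walk is Zariski dense, the dimension on every partial flag space equals the Lyapunov dimension.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Exact dimension}

Throughout, $\mu$ is a probability on $G=\SL_d(\R)$ with $\int\log\|g\|\,d\mu(g)<\infty$. A two-sided sequence $(g_n)$ of independent matrices of law $\mu$ has Lyapunov exponents $\chi_1>\dots>\chi_N$ and a random Oseledets splitting $\R^d=E_1\oplus\dots\oplus E_N$, whose law we call $M$. The unstable flag $x$ and the stable flag $\xi$ are given by
\[x_i=E_1\oplus\dots\oplus E_i,\qquad \xi_i=E_i\oplus\dots\oplus E_N,\]
and we write $\nu,\nu'$ for their laws. For $Q\subset\{1,\dots,N-1\}$, let $\nu_Q$ be the law of $x_Q=(x_i)_{i\in Q}$ on the corresponding partial flag space $\F_Q$. A measure is exact dimensional if its local dimension exists and is constant almost everywhere.

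Ledrappier and Lessa \cite{ll2} proved that these measures are exact dimensional when $\mu$ has countable support, and asked whether that hypothesis can be weakened. It can be removed.

\begin{theorem}\label{exact}
For every $\mu$ with finite first moment, the measures $\nu_Q$ and $M$ are exact dimensional.
\end{theorem}

For $d=2$ see Hochman and Solomyak \cite{hs}. With several contraction rates, the earlier results \cite{ra1,ll1,ll2} need $\mu$ to be discrete. So does the recent theorem of Brown and Rodriguez Hertz \cite{brh} on random diffeomorphisms, which also assumes finite entropy. Mukherjee \cite{mu} allows arbitrary driving measures, but only one contraction rate.

\subsection{Lyapunov dimension}

Suppose now that $\mu$ is \emph{Zariski dense}, that is, its support generates a Zariski dense subgroup of $G$. Then $N=d$. For a pair $\alpha=(i,j)$ with $i<j$ put $\la_\alpha=\chi_i-\chi_j$. Let $\Phi_Q$ be the set of pairs such that $i\le q<j$ for some $q\in Q$, and for $t\in[0,\infty]$ let
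\[\mathcal D_Q(t)=\max\Big\{\sum_{\alpha\in\Phi_Q}\gamma_\alpha:\ 0\le\gamma_\alpha\le1,\ \sum_{\alpha\in\Phi_Q}\gamma_\alpha\la_\alpha\le t\Big\}.\]
The \emph{Lyapunov dimension} is $\dim_{\rm LY}\nu_Q=\mathcal D_Q(\kappa(\mu,\nu_Q))$, where
\[\kappa(\mu,\nu_Q)=\iint\log\frac{dg_*\nu_Q}{d\nu_Q}\,dg_*\nu_Q\,d\mu(g)\]
is the Furstenberg entropy. The inequality $\dim\le\dim_{\rm LY}$ is proved for discrete $\mu$ in \cite{ll1,ll2}, and finding conditions for equality is stated as an open problem in \cite{ll2}. We show that Zariski density is enough, and we also compute the entropy.

For a point $y$ of a Euclidean space, let $\cube y_s$ be the cube containing $y$ in the standard grid of mesh $e^{-s}$. This applies to matrices, and also to subspaces and flags, which we represent by orthogonal projections. With $H$ denoting Shannon entropy, set
\[h(\mu)=\sup_{C>0}\ \limsup_{n\to\infty}\frac1nH\big(\cube{g_1\cdots g_n}_{Cn}\big)\in[0,\infty].\]

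\begin{theorem}\label{lyap}
Let $\mu$ be Zariski dense with finite first moment. For every $Q$,
\[\kappa(\mu,\nu_Q)=\min\Big\{h(\mu),\sum_{\alpha\in\Phi_Q}\la_\alpha\Big\},\qquad
\dim\nu_Q=\dim_{\rm LY}\nu_Q=\mathcal D_Q(h(\mu)).\]
Moreover $\dim\nu'=\dim\nu$ and $\dim M=2\dim\nu$.
\end{theorem}

A finitely supported $\mu$ is \emph{exponentially separated} if, for some $C$ and infinitely many $n$, distinct atoms of $\mu^{*n}$ are at distance at least $e^{-Cn}$. This holds when the matrices have algebraic entries. Let $h_{\rm RW}(\mu)=\lim\frac1nH(\mu^{*n})$.

\begin{corollary}\label{rw}
If in addition $\mu$ is exponentially separated, or is carried by a discrete subgroup, then $\dim\nu_Q=\mathcal D_Q(h_{\rm RW}(\mu))$ for every $Q$.
\end{corollary}

Equality with the Lyapunov dimension was known for $d=2$ (see \cite{hs}) and for Hitchin representations \cite{ll1}. Li, Pan and Xu \cite{lpx} obtained it for $d=3$ and exponentially separated $\mu$. For finite affine iterated function systems, the analogous equality was recently proved in all dimensions by Li, Pan and Zhang \cite{lpz}, without a separation condition; their method does not determine the Furstenberg entropy.

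Zariski density cannot simply be dropped from theorem \ref{lyap}. A Zariski dense walk on $\SL_2(\R)$, placed in a corner of $\SL_3(\R)$, has exponents $\chi,0,-\chi$, so that $\dim\nu=\kappa(\mu,\nu)/2\chi$ is half of $\dim_{\rm LY}\nu$. We do not decide whether corollary \ref{rw} holds for all finitely supported Zariski dense $\mu$. The corresponding statement for self-similar measures on the line is announced in \cite{oa}.

\subsection{Entropy of configuration spaces}

We work with the configuration spaces of \cite{ll1,ll2}, viewed as quotients of a unipotent group. Theorem \ref{lyap} comes from a dichotomy: each of these spaces has either the largest entropy allowed by its exponents, or entropy $h(\mu)$.

For quotients by normal subgroups we use entropy growth. The combination of multiscale entropy, the Kaimanovich--Vershik inequality \cite{kv} and the central limit theorem is due to Hochman \cite{ho}, and linearization is used as in \cite{hs,bhr,lpx}. From Rapaport's work on diagonal self-affine measures \cite{ra2} we take the partitions shaped by the exponents, and the choice of a quotient all of whose proper quotients have full dimension. Random partitions of this kind appear in \cite{fe}. The point here is that, at the scales of the dynamics, a small perturbation of a matrix acts as a central translation.

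The other quotients are reduced to normal ones by comparing two pasts that lead to the same configuration. This is a commutator argument, in the spirit of the high entropy method of Einsiedler and Katok \cite{ek}. Fiber measures are also the source of the dimension gain in \cite{lpz}.

\subsection{Organization of the paper}

Section \ref{results} introduces coordinates and states the results for configuration spaces. Theorem \ref{exact} is proved in section \ref{additivity}. Section \ref{information} contains two tools, which are applied to non-normal quotients in section \ref{commutator} and to normal ones in sections \ref{growth} and \ref{recover}. Section \ref{final} completes the proof of theorem \ref{lyap}.

\section{Statement of results}\label{results}

Let $\Omega=G^\Z$, with the measure $\PP=\mu^\Z$ and the left shift $\sigma$. Put $g^{(k)}=g_{-1}\cdots g_{-k}$, and let $\G_k$ be the $\sigma$-algebra generated by $g_{-1},\dots,g_{-k}$. We call $\G_\infty$ the \emph{past} and $(g_n)_{n\ge0}$ the \emph{future}. The flag $x$ is a function of the past and $\xi$ is a function of the future. We write $x^k=x\circ\sigma^{-k}=(g^{(k)})^{-1}x$, and similarly $\xi^k$. Mutual information is denoted by $I$.

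\subsection{Unipotent coordinates}

Let $d_i=\dim E_i$ and split $\R^d=\R^{d_1}\oplus\dots\oplus\R^{d_N}$. Define flags $o$ and $F$ by $o_i=\bigoplus_{j\le i}\R^{d_j}$ and $F_i=\bigoplus_{j\ge i}\R^{d_j}$. Let $U$ be the group of block lower triangular matrices with identity diagonal blocks. The orbit $Uo$ is the open set of flags transverse to $F$, and $\pi(uo)=u$ is a chart on it.

Choose a Borel map $\xi\mapsto\rho(\xi)\in\SO(d)$ with $\rho(\xi)F=\xi$, and set
\[X=\pi(\rho(\xi)^{-1}x)\in U,\qquad X^k=X\circ\sigma^{-k}.\]
The matrix $\rho(\xi)^{-1}g^{(k)}\rho(\xi^k)$ fixes $F$, so it equals $u_ka_k$ with $u_k\in U$ and $a_k$ block diagonal. Writing $A_k$ for conjugation by $a_k$, we have
\[X=\Psi_k(X^k),\qquad\text{where }\Psi_k(y)=u_kA_k(y).\]
The map $\Psi_k$ is determined by $\xi$ and $\G_k$.

The elements of $\Phi=\{(i,j):1\le i<j\le N\}$ are called \emph{roots}. For $\alpha=(i,j)$, the entry $y_\alpha$ of a matrix $y$ is its block in column $i$ and row $j$. We write $|y|$ for the largest modulus of a coefficient. By Oseledets' theorem, almost surely
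\begin{equation}\label{osel}
|X^k|=e^{o(k)},\quad\text{and $A_k$ has singular values $e^{-k\la_\alpha+o(k)}$ on the entry $\alpha$.}
\end{equation}

\subsection{Configuration spaces}

A set $S\subset\Phi$ is \emph{closed} if $(i,j),(j,k)\in S$ implies $(i,k)\in S$. In that case the elements of $U$ whose entries in $\Phi\setminus S$ vanish form a group $U_S$. Solving for the entries in increasing order of $j-i$ shows that each coset $uU_S$ contains exactly one element $\varsigma_S(u)$ whose entries in $S$ vanish, and that $\varsigma_S$ is polynomial. Define
\[E_S=(\xi,XU_S),\qquad\kappa(S)=I(g_{-1};E_S).\]
The entropy $\kappa(S)$ is nonincreasing in $S$, and $\kappa(\Phi)=0$.

Knowing $E_S$ amounts to knowing the spaces $E_i\oplus\bigoplus_{(i,j)\in S}E_j$ for all $i$. Thus $E_S$ is the random configuration of \cite{ll2} for the admissible topology with atoms $\{i\}\cup\{j:(i,j)\in S\}$. We use the following results, which are proved there under the first moment assumption alone.

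\begin{theorem}[{\cite[Theorem 2.1, Lemma 2.6, Theorem 2.7 and Section 7]{ll2}}]\label{known}
The numbers $\kappa(S)$ are finite, and $\kappa(\Phi\setminus\Phi_Q)=\kappa(\mu,\nu_Q)$. If $\alpha\notin S$ and both $S$ and $S\cup\{\alpha\}$ are closed, then the law of $XU_S$ given $E_{S\cup\{\alpha\}}$ is almost surely exact dimensional, of dimension $(\kappa(S)-\kappa(S\cup\{\alpha\}))/\la_\alpha$.
\end{theorem}

Since $\kappa(S)$ is finite, the law of $E_S$ given $(\xi,\G_1)$ has a density with respect to its law given $\xi$. The logarithm $f_S$ of this density, evaluated at $E_S$, is integrable with mean $\kappa(S)$. Transporting by $\Psi_k$ gives, for $n\ge n'$,
\begin{equation}\label{cocycle}
\log\frac{d\PP(E_S\in\cdot\mid\xi,\G_n)}{d\PP(E_S\in\cdot\mid\xi,\G_{n'})}(E_S)=\sum_{k=n'}^{n-1}f_S\circ\sigma^{-k},\qquad I(\G_n;E_S)=n\kappa(S).
\end{equation}

\subsection{Dimension formula}

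List $\Phi_Q$ as $\alpha_1,\dots,\alpha_m$ with $\la_{\alpha_1}\le\dots\le\la_{\alpha_m}$, and let $S^t=\Phi\setminus\{\alpha_1,\dots,\alpha_t\}$. These sets are closed. Indeed $S^m$ is closed, and a closed set remains closed when one adds a missing root of largest exponent.

\begin{theorem}[Additivity of dimensions]\label{add}
For every $\mu$ with finite first moment, $\nu_Q$ is exact dimensional and
\[\dim\nu_Q=\sum_{t=1}^m\frac{\kappa(S^t)-\kappa(S^{t-1})}{\la_{\alpha_t}}.\]
\end{theorem}

\subsection{Entropy formula}

In this subsection, and from section \ref{information} on, $\mu$ is Zariski dense. We use three classical consequences (\cite{gr,gm}; see \cite[Chapters 4 and 10]{bq}). All $d_i$ equal $1$. The measures $\nu$ and $\nu'$ vanish on proper algebraic subsets. Almost surely, every limit point of $\wedge^ig^{(k)}/\|\wedge^ig^{(k)}\|$ has image $\wedge^ix_i$.

Put $\Lambda(S)=\sum_{\alpha\notin S}\la_\alpha$. The fibers in theorem \ref{known} are now lines, so adding a root $\alpha$ lowers $\kappa$ by at most $\la_\alpha$. Hence $\kappa(S)\le\Lambda(S)$. We call $S$ \emph{full} when equality holds.

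\begin{theorem}[Entropy of configuration spaces]\label{entropy}
For every closed $S$ one has $\kappa(S)=\min\{h(\mu),\Lambda(S)\}$.
\end{theorem}

Order the roots by inclusion of the intervals $[i,j]$. An \emph{ideal} is a set $S$ such that $\beta\ge\alpha\in S$ implies $\beta\in S$; the group $U_S$ is then normal in $U$. The union of a closed set and an ideal is closed. The \emph{core} of a closed set is the largest ideal it contains. Theorem \ref{entropy} follows from two propositions.

\begin{proposition}[Non-normal quotients]\label{nonnormal}
Let $S$ be closed and not an ideal. Assume that every closed set containing $S$ and having a strictly larger core is full. Then at least one of the following holds:
\begin{enumerate}
\item for some $\beta\notin S$, the set $S\cup\{\beta\}$ is closed and $\kappa(S\cup\{\beta\})=\kappa(S)-\la_\beta$;
\item some closed set $S^-\subsetneq S$ has the same core and the same entropy as $S$.
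\end{enumerate}
\end{proposition}

\begin{proposition}[Normal quotients]\label{normal}
Let $S$ be an ideal that is not full, and assume that every strictly larger ideal is full. Then $\kappa(S)\ge h(\mu)$.
\end{proposition}

\section{Proof of Theorem \ref{add}}\label{additivity}

Denote by $\delta$ the sum in the statement.

\subsection{Proof of the lower bound}

This half is as in \cite{ll1,ll2}. By \cite[Lemma 11.3.1]{ly}, if a probability on $\R^p\times\R^q$ has a projection of lower local dimension at least $a$ and conditional measures of lower local dimension at least $b$, almost everywhere, then its own lower local dimension is at least $a+b$ almost everywhere. Condition on $\xi$ and apply this, with theorem \ref{known}, to the submersions $U/U_{S^t}\to U/U_{S^{t-1}}$ for $t=1,\dots,m$. The map $uU_{S^m}\mapsto\rho(\xi)uo_Q$ is a diffeomorphism onto an open subset of $\F_Q$, and it carries the conditional law of $XU_{S^m}$ to $\nu_Q$. So the lower local dimension of $\nu_Q$ is at least $\delta$ almost everywhere.

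\subsection{Proof of the upper bound}

We compare the probabilities of a single cube under a chain of conditionings. For a discrete variable $W$, let $\imath(W|\HH)=-\log p(W)$, where $p$ is the law of $W$ given $\HH$.

\begin{lemma}\label{pointwise}
Let $W,W'$ be discrete variables and $\HH\subset\HH'$ be $\sigma$-algebras, all depending on an integer $r$. The following hold almost surely as $r\to\infty$.
\begin{enumerate}
\item If almost surely, for large $r$, $W$ lies in a set of at most $C$ values determined by $W'$, then $\imath(W|\HH)\le\imath(W'|\HH)+o(r)$.
\item Suppose that the law of a variable $E$ given $\HH'$ has density $\varphi$ with respect to its law given $\HH$, and that $W$ is determined by $E$ and $\HH$. Then
$\imath(W|\HH)\le\imath(W|\HH')+\log\varphi(E)+o(r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Borel--Cantelli lemma, nonnegative variables with bounded expectations are eventually at most $r^2$. For (1), apply this to $\exp\imath(W|W',\HH)$ restricted to the event that $W$ is in the given set. Its expectation is at most $C$, and $\imath(W|\HH)\le\imath(W'|\HH)+\imath(W|W',\HH)$.

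For (2), let $p,p'$ be the laws of $W$ given $\HH,\HH'$. The expectation of $p'(W)/(p(W)\varphi(E))$ given $\HH'$ is at most $\sum_wp(w)\,p'(w)/p(w)\le1$.
\end{proof}

Fix $\e>0$. Let $n_t=\lceil(1+\e)r/\la_{\alpha_t}\rceil$ for $1\le t\le m$, and $n_{m+1}=0$. For $0\le t\le m$, let $\HH_t$ be generated by $\xi$ and $\G_{n_{t+1}}$, so that $\HH_m\subset\dots\subset\HH_0$. With $k=n_{t+1}$, put
\[y_t=\rho(\xi)\,\Psi_k(\varsigma_{S^t}(X^k))\,o_Q .\]
This flag is determined by $\HH_t$ and $E_{S^t}$. In particular $y_0$ is $\HH_0$-measurable. Also $y_m=x_Q$.

For $t<m$ we have $y_t=\rho(\xi)XA_k(w)o_Q$, where $w=\varsigma_{S^m}\big((X^k)^{-1}\varsigma_{S^t}(X^k)\big)$. The nonzero entries of $w-\id$ are among $\alpha_{t+1},\dots,\alpha_m$, and $|w|=e^{o(k)}$. By \eqref{osel}, almost surely $\dist(y_t,x_Q)\le e^{-r}$ for large $r$.

Let $W=\cube{x_Q}_r$ and $W_t=\cube{y_t}_r$. Part (1) of the lemma allows us to exchange $W$ and $W_t$, under any conditioning, at a cost $o(r)$. Applying part (2) to $W_t$ and $E_{S^t}$, and using \eqref{cocycle} and the ergodic theorem, we get
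\[\imath(W|\HH_t)\le\imath(W|\HH_{t-1})+(n_t-n_{t+1})\kappa(S^t)+o(r),\qquad\imath(W|\HH_0)=o(r).\]
Since $x_Q$ is independent of $\xi$, summation gives, almost surely,
\[-\log\nu_Q(\cube{x_Q}_r)\le\sum_{t=1}^mn_t\big(\kappa(S^t)-\kappa(S^{t-1})\big)+o(r)=(1+\e)\delta r+o(r).\]
The cube has diameter $O(e^{-r})$ and $\e$ is arbitrary. This proves theorem \ref{add}.

\subsection{Proof of theorem \ref{exact}}

Theorem \ref{add} applies to $\nu_Q$, and to $\nu'$ by considering the law of $g^{-1}$. The space of splittings is diffeomorphic to the open set of transverse pairs of flags, and $M$ corresponds to $\nu\times\nu'$. So $M$ is exact dimensional, of dimension $\dim\nu+\dim\nu'$. \qed

\section{Information in approximate configurations}\label{information}

\subsection{Conventions}

From now on, random objects may depend on an integer parameter tending to infinity, and may be defined on an extension of $\Omega$. For random quantities, $O(1)$ means tight and $o(1)$ means convergent in probability to zero, or to the identity in a group. A variable $Y$ is \emph{tempered} if $\log^+|Y|=o(n)$, where $n$ is the parameter. Our statements involve $\om$ only through $\xi$ and the past, so they apply to any pair with the same joint law.

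The letter $K$ always denotes a uniform element of $\{0,\dots,n-1\}$, where $n$ is the current parameter, chosen independently of the data. Conditioning on an object indexed by $K$ includes conditioning on $K$.

We often use Fano's inequality in the following form. If $W$ lies in an $\A$-measurable finite set $\mathcal W$, and on an event $\mathcal E$ it lies in an $\A$-measurable set of at most $p$ elements, then
\begin{equation}\label{fano}
H(W|\A)\le\log(2p)+\E\big[1_{\mathcal E^c}\log\#\mathcal W\big].
\end{equation}

Let $e_\alpha$ be the elementary matrix of the entry $\alpha$, and let $\delta_r$ be the automorphism of $U$ multiplying each entry $\alpha$ by $e^{r\la_\alpha}$. We have $A_ke_\alpha=\pm e^{-\tau_\alpha(k)}e_\alpha$, where $\tau_\alpha(k)$ is a Birkhoff sum over $\sigma^{-1}$ of an integrable function of mean $\la_\alpha>0$. A star denotes a running maximum: $\tau^*_\alpha(k)=\max_{j\le k}\tau_\alpha(j)$. Because the mean is positive, $\tau_\alpha^*(k)-\tau_\alpha(k)$ is bounded by a finite function of $\sigma^{-k}\om$, and is therefore tight.

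\subsection{A lower bound for mutual information}

A random sequence $(J_k)$ in a fixed finite set is \emph{slow} if $\PP(J_K\ne J_{K+1})\to0$. A slow sequence of length $n$ has entropy $o(n)$. It also satisfies, for $f\in L^1(\PP)$ and every value $j$,
\begin{equation}\label{slow}
\E\big[1_{J_K=j}\,f(\sigma^{-K}\om)\big]=\PP(J_K=j)\,\E f+o(1).
\end{equation}
Indeed, for fixed $p$ the left side changes by $o(1)$ when $f$ is replaced by $\frac1p\sum_{i<p}f\circ\sigma^{-i}$, and this average tends to $\E f$ in $L^1$ as $p\to\infty$.

\begin{lemma}[Decoding]\label{decode}
Let $\xi$ be $\B$-measurable and let $(S_k)$ be a slow sequence of closed sets. Suppose that there are $\hat X^k\in U$, determined by $\B$, $\G_k$ and $S_k$, such that $\hat X^K\in o(1)\,X^KU_{S_K}$. Then
\[I(\G_n;\B)\ge n\,\E\kappa(S_K)-o(n).\]
\end{lemma}
\begin{proof}
At a cost $o(n)$ we may add the sequence $(S_k)$ to $\B$. Let $W_k=(S_k,\xi^k,\hat X^kU_{S_k})$. By the chain rule and the independence of the matrices,
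\[\frac1nI(\G_n;\B)=\frac1n\sum_{k<n}I(g_{-k-1};\B,\G_k)\ge I(g_{-K-1};W_K).\]
Pass to a subsequence along which $S_K$ converges in law to some $J$, taken independent of $\om$. By \eqref{slow} and the hypothesis, $(g_{-K-1},W_K)$ converges in law to $(g_{-1},(J,E_J))$. Mutual information is lower semicontinuous under convergence in law, and $I(g_{-1};J,E_J)=\E\kappa(J)$.
\end{proof}

\begin{corollary}\label{upper}
For every closed $S$ one has $\kappa(S)\le h(\mu)$.
\end{corollary}
\begin{proof}
Let $y$ be an independent flag of law $\nu$, and let $\bar g\in G$ be a representative of the cube $\cube{g^{(n)}}_{Cn}$. If $C$ is large, the flag $\hat x^K=(g^{(K)})^{-1}\bar gy$ is at distance $o(1)$ from $g_{-K-1}\cdots g_{-n}y$. The latter flag and $x^K$ are independent and identically distributed given $g_{-K-1},\dots,g_{-n}$. Since $x$ is a function of the past and $n-K\to\infty$ in probability, they too are at distance $o(1)$.

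Apply lemma \ref{decode} with $\B$ generated by $(\xi,y,\bar g)$, with $S_k=\emptyset$, and with $\hat X^k=\pi(\rho(\xi^k)^{-1}\hat x^k)$. It gives $H(\bar g)\ge I(\G_n;\B)\ge n\kappa(\emptyset)-o(n)$.
\end{proof}

\subsection{Alignment with the axes}

Two roots may have the same exponent; this happens, for instance, for symmetric $\mu$ when $d\ge3$. Their cocycles nevertheless drift apart.

\begin{lemma}\label{resonance}
Let $\alpha\ne\beta$ be roots. For arbitrary real random variables $s_n$, we have $|\tau_\alpha(K)-\tau_\beta(K)+s_n|\to\infty$ in probability.
\end{lemma}
\begin{proof}
Let $f=\tau_\alpha(1)-\tau_\beta(1)$, and consider the laws of $(\sigma^{-K}\om,\tau_\alpha(K)-\tau_\beta(K)+s_n)$ on $\Omega\times[-\infty,\infty]$. Their first marginal is $\PP$. They therefore have limit points against bounded test functions that are measurable in $\om$ and continuous in the second variable. Every limit point is invariant under $(\om,s)\mapsto(\sigma^{-1}\om,s+f(\om))$.

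If the lemma fails, some limit point charges $\Omega\times\R$. By ergodicity, almost all of its conditional measures charge $\R$. The smallest median $w(\om)$ of their restrictions to $\R$ satisfies $f=w\circ\sigma^{-1}-w$.

The difference $w\circ\sigma^k-w$ depends only on the future. If $\om,\om'$ have the same future and independent pasts, then $w(\sigma^k\om)-w(\sigma^k\om')\to0$ in probability, as one sees by approximating $w$ by a function of finitely many coordinates. Hence $w(\om)=w(\om')$, and $w$ is a function of the future.

Let $p_i$ be the modulus of the product of the first $i$ diagonal entries of $a_1$. Then $f=\sum_{i<d}c_i\log p_i$, with integers $c_i$ not all zero. Let $D_i(x,\xi)$ be the Jacobian of the projection $x_i\to\R^d/\xi_{i+1}$, and let $D=\sum c_i\log D_i$. The quantity $p_iD_i(x^1,\xi^1)/D_i(x,\xi)$ is the Jacobian of $g_{-1}$ on $x^1_i$, which depends only on the past. So $(w+D)\circ\sigma^{-1}-(w+D)$ depends only on the past. By the argument above with time reversed, $w+D$ is a function of the past.

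It follows that
\[D(x,\xi)+D(x',\xi')=D(x,\xi')+D(x',\xi)\]
for $\nu^2\times\nu'^2$-almost every quadruple. After exponentiating and squaring, this is an algebraic identity, so it holds whenever the four pairs are transverse. Choose $i$ with $c_i\ne0$. Let $x$ tend to a flag that is transverse to $\xi'$ and at which $D_i(\cdot,\xi)$ is the only one of the $D_j(\cdot,\xi)$ to vanish. Exactly one term diverges, a contradiction.
\end{proof}

\begin{lemma}[Dominant axis]\label{axis}
Let $v$ be any random vector in the span of the $e_\alpha$, possibly depending on $n$. On $\{v\ne0\}$, let $J_k$ be the first root at which $A_k^{-1}v$ has an entry of largest modulus. On $\{v=0\}$, put $J_k=*$, with $\la_*=0$. Then $(J_k)$ is slow, $A_K^{-1}v/|A_K^{-1}v|=\pm e_{J_K}+o(1)$ on $\{v\neq0\}$, and
\[\E\big[1_{v\ne0}\log(|\delta_nv|/|v|)\big]=n\,\E\la_{J_K}+o(n).\]
\end{lemma}
\begin{proof}
By lemma \ref{resonance}, the ratio of the second largest entry of $A_K^{-1}v$ to the largest is $o(1)$. Since $\tau(K+1)-\tau(K)$ is tight, the first two claims follow.

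The increment $\log|A_{k+1}^{-1}v|-\log|A_k^{-1}v|$ equals $\tau_{J_k}(1)\circ\sigma^{-k}$ when $J_k=J_{k+1}$, and its modulus is always at most $\max_\alpha|\tau_\alpha(1)|\circ\sigma^{-k}$. Sum over $k$, and use \eqref{slow} and the convergence $\tau_\alpha(n)/n\to\la_\alpha$ in $L^1$.
\end{proof}

\section{Proof of Proposition \ref{nonnormal}}\label{commutator}

\subsection{Coordinates on a fiber}

Since $S$ is not an ideal, some root of $S$ leaves $S$ when its interval is extended by one unit. So there are roots $\beta$ for which $S\cup\{\beta\}$ is not closed. Let $\beta_0$ be a maximal one, and abbreviate $e_0=e_{\beta_0}$, $\la_0=\la_{\beta_0}$. Put
\[R=\{\beta:\beta>\beta_0\}\setminus S,\qquad S^+=S\cup R,\qquad S^{++}=S^+\cup\{\beta_0\}.\]
The set $R$ is nonempty, and $S\cup\{\beta\}$ is closed for every $\beta\in R$. The sets $S^+$ and $S^{++}$ are closed and have larger cores than $S$. They are therefore full, and
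\begin{equation}\label{fullstep}
\kappa(S^+)-\kappa(S^{++})=\la_0.
\end{equation}

Let $V$ be spanned by the $e_\beta$ with $\beta\in R$. The span of all $e_\beta$ with $\beta\ge\beta_0$ is normalized by $U$, and the product of any two of its elements is zero. Modulo the entries in $S$, it is $\R e_0\oplus V$. The group $U_S$ acts on this quotient by conjugation. It fixes $V$ pointwise, because each $S\cup\{\beta\}$ with $\beta\in R$ is closed. Hence $u\in U_S$ sends $e_0$ to $e_0+v(u)$, where $v:U_S\to V$ is a homomorphism.

The differential of $v$ sends $e_\alpha$ to $[e_\alpha,e_0]$ modulo the entries in $S$. The nonzero images lie on distinct axes, and there is at least one because $S\cup\{\beta_0\}$ is not closed. Thus $\ker v=U_{S^-}$ for a closed set $S^-\subsetneq S$. This set contains the core of $S$.

For $y\in U$, the \emph{chart at $y$} is the parametrization $(s,z)\mapsto y(\id+se_0+z)U_S$ of $yU_{S^{++}}/U_S$ by $\R\times V$. If $y'=y(\id+s_0e_0+z_0)u$ with $u\in U_S$, the change from the chart at $y'$ to the chart at $y$ is
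\begin{equation}\label{change}
(s,z)\mapsto(s_0+s,\ z_0+z+s\,v(u)).
\end{equation}
In the charts at $X$ and $X^k$, the map $\Psi_k^{-1}$ is $A_k^{-1}$.

\subsection{Two pasts with the same configuration}

Let $\om'$ be a conditionally independent copy of $\om$ given $E_S$, and mark its variables with a prime. Then $\xi'=\xi$ and $X^{-1}X'\in U_S$. Set $v=v(X^{-1}X')$.

If $v=0$ almost surely, then $E_{S^-}$ agrees with a conditionally independent copy of itself given $E_S$. It is then a function of $E_S$, and alternative (2) holds. Assume from now on that $\PP(v\ne0)>0$.

On $\{v\ne0\}$, let $\beta(v)$ be a root of largest exponent among those with $v_\beta\ne0$, and put $\theta=\la_{\beta(v)}/\la_0>1$. On $\{v=0\}$, put $\beta(v)=*$ and $\theta=1$. Fix an integer $C$ larger than all values of $\theta$. Let $\B$ be generated by $E_{S^{++}}$, $\G'_n$ and $\beta(v)$. By \eqref{cocycle} and conditional independence,
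\begin{align}
I(\G_{Cn};\B)&\le Cn\,\kappa(S^{++})+I(E_S;\G_n'\mid E_{S^{++}})+O(1)\notag\\
&=Cn\,\kappa(S^{++})+n\big(\kappa(S)-\kappa(S^{++})\big)+O(1).\label{budget}
\end{align}
We will bound the same quantity from below by lemma \ref{decode}.

Let $P=\Psi_n(\varsigma_{S^{++}}(X^n))$, and let $\LL$ be the line $z=0$ of the chart at $P$. Both are determined by $E_{S^{++}}$ and $\G_n$. Their analogues $P'$ and $\LL'$ are $\B$-measurable. We have $P=XA_n(w)$, where $w\in U_{S^{++}}$ has a law independent of $n$. So by \eqref{change}, the two lines have the following equations in the chart at $X$:
\[\LL:\ z=p+sq,\qquad\LL':\ z=p'+s(v+q'),\]
with
\[|p_\beta|,|p'_\beta|\le e^{-n\la_\beta+o(n)},\qquad|q_\beta|,|q'_\beta|\le e^{-n(\la_\beta-\la_0)+o(n)}.\]
The point $P'U_S$ of $\LL'$ has $|s|\le e^{-n\la_0+o(n)}$.

Let $J_k$ be associated with $v$ by lemma \ref{axis}. We define $S_k$ and the coset $\hat X^kU_S$, for $k<Cn$, in four ranges. The estimates below are for $k=K$; note that $K/n$ is unlikely to be close to an endpoint of a range.

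\smallskip
\emph{For $k<n/\theta$}, take $S_k=S$ and $\hat X^k=\Psi_k^{-1}(P')$. In the chart at $X^k$ its coordinates are bounded, up to factors $e^{o(n)}$, by $e^{(k-n)\la_0}$ and $e^{(k-n)\la_\beta}+|v_\beta|e^{k\la_\beta-n\la_0}$. They are $o(1)$.

\smallskip
\emph{For $n/\theta\le k<n$}, take $S_k=S\cup\{J_k\}$. In the chart at $X^k$, the line $\Psi_k^{-1}\LL'$ passes within $o(1)$ of the origin, with direction $A_k^{-1}(e_0+q'+v)$. We have $|A_k^{-1}(e_0+q')|\le e^{n\la_0+o(n)}$, which is negligible compared with $|A_k^{-1}v|=e^{k\theta\la_0+o(n)}$. So the normalized direction is $\pm e_{J_k}+o(1)$. Choose a point of this line minimizing a fixed proper nonnegative continuous function on $U/U_S$. This point is tight, so its coordinates are $O(1)e_{J_k}+o(1)$.

\smallskip
\emph{For $n\le k<\theta n$}, take $S_k=S^+$. Now $P$ is also known. Take the point of $\LL'$ whose coordinate $\beta=\beta(v)$ vanishes in the chart at $P$. In the chart at $X$ it satisfies $s(v_\beta+q'_\beta-q_\beta)=p_\beta-p'_\beta$, so $|s|\le e^{-n\theta\la_0+o(n)}$. We choose its image under $\Psi_k^{-1}$, whose first coordinate is $o(1)$.

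\smallskip
\emph{For $\theta n\le k<Cn$}, take $S_k=S^{++}$ and $\hat X^k=\varsigma_{S^{++}}(X^k)$.

\smallskip
The sequence $(S_k)$ is slow, and $\hat X^K\in o(1)X^KU_{S_K}$ in each range. Let
\[\gamma=\max_{\beta\in R}\frac{\kappa(S)-\kappa(S\cup\{\beta\})}{\la_\beta}\in[0,1].\]
In the second range $\kappa(S_k)\ge\kappa(S)-\gamma\theta\la_0$. Lemma \ref{decode} and \eqref{fullstep} therefore give
\begin{align*}
I(\G_{Cn};\B)\ge{}&Cn\,\kappa(S^{++})+n\big(\kappa(S)-\kappa(S^{++})\big)\\
&-n\,\E\big[(1-1/\theta)\gamma\theta\la_0\big]+n\,\E\big[(\theta-1)\la_0\big]-o(n).
\end{align*}
Comparison with \eqref{budget} yields $(1-\gamma)\E(\theta-1)\le0$. Hence $\gamma=1$, which is alternative (1). \qed

\section{Entropy growth on normal quotients}\label{growth}

In this section and the next, $S$ is as in proposition \ref{normal}. Write $\kappa=\kappa(S)$ and $c=\Lambda(S)-\kappa>0$. Let $\Pi$ be the set of maximal roots of $\Phi\setminus S$. For $\alpha\in\Pi$ the ideal $S\cup\{\alpha\}$ is full, so
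\begin{equation}\label{gain}
\kappa(S\cup\{\alpha\})+\la_\alpha=\kappa+c.
\end{equation}

We work in the group $\bar U=U/U_S$, with coordinates $(y_\alpha)_{\alpha\notin S}$, and keep the notation $X,\Psi_k,\pi$ for the induced objects. Let $V$ now be the span of the $e_\alpha$ with $\alpha\in\Pi$. For $z\in V$, the element $\id+z$ is central in $\bar U$, and multiplication by it is $y\mapsto y+z$ in coordinates.

\subsection{Entropy at the scales of the dynamics}

The left translates of the half-open unit cube by the integer points tile $\bar U$. Their images under $\delta_{-r}$ are the \emph{cells of level $r$}. Let $[y]_r$ be the cell of $y$ if $|y|\le e^r$, and an extra symbol otherwise. It takes $e^{O(r)}$ values. Put
\[H_r(Y|\A)=H([Y]_r|\A).\]

If $Y$ is tempered, then $[Y]_r$ determines a point $\hat Y=Y\delta_{-r}(O(1))$. Conversely, by \eqref{fano},
\begin{equation}\label{locate}
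H_r(Y|\A)=o(r)\quad\text{if $\delta_r(\hat Y^{-1}Y)$ is tempered for some $\A$-measurable $\hat Y$.}
\end{equation}
In particular, for tempered $Y$, the entropy $H_r(Y|\A)$ changes by $o(r)$ when $Y$ is multiplied on the left by a tempered $\A$-measurable element, or on the right by an element $\delta_{-r}(O(1))$.

\begin{lemma}[Segments]\label{segment}
Let $\A$ be independent of the past, with $\xi$ measurable with respect to $\A$. Then
\begin{equation}\label{base}
H_r(X|\A)=r\kappa+o(r).
\end{equation}
Let $v\in V$ be $\A$-measurable, with $|v|\in\{0\}\cup[\e,1/\e]$ for a fixed $\e>0$. Let $s$ be a standard Gaussian variable independent of $(\A,\G_\infty)$. Then
\[H_r(X+sv|\A)\ge r\big(\kappa+c\,\PP(v\ne0)\big)-o(r).\]
\end{lemma}
\begin{proof}
By \eqref{locate} with $\hat Y=u_r$, we have $H_r(X|\A,\G_r)=o(r)$. Hence
\[H_r(X|\A)\le I(\G_r;E_S|\A)+o(r)=r\kappa+o(r).\]
The opposite inequality is the case $v=0$ of the second claim.

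Let $Y=X+sv$. Since $\A$ is independent of the past,
\[H_r(Y|\A)\ge I(\G_r;\A,[Y]_r)+H_r(Y|\A,\G_\infty).\]
Given $X$ and $v\ne0$, a cell of level $r$ confines $s$ to an interval of length $O(1/|\delta_rv|)$. By lemma \ref{axis}, the last term is at least $r\,\E\la_{J_K}-o(r)$.

Let $\hat Y$ be the point determined by $[Y]_r$. Then $\Psi_K^{-1}(\hat Y)=X^K+sA_K^{-1}v+o(1)$. Let $\hat X^K$ be the point of $\Psi_K^{-1}(\hat Y)+\R A_K^{-1}v$ closest to the origin of the coordinates. By lemma \ref{axis}, it equals $X^K+O(1)e_{J_K}+o(1)$, with no middle term if $v=0$. Apply lemma \ref{decode} with $S_k=S\cup\{J_k\}$ if $v\ne0$, and $S_k=S$ otherwise. The first term is then at least $r\,\E\kappa(S_K)-o(r)$. Adding the two bounds and using \eqref{gain} gives the claim.
\end{proof}

\begin{lemma}[Passing to a window]\label{window}
Let $Y\in\bar U$ be tempered and let $(\A_k)_{k\ge0}$ be increasing $\sigma$-algebras, all depending on $r$. Let $\Theta_k(y)=y_k\tilde A_k(y)$ be $\A_k$-measurable, with $\tilde A_k$ conjugation by a diagonal matrix, and put $Y_k=\Theta_k^{-1}(Y)$. Suppose that $Y_K$, $A_K^{-1}\tilde A_K$ and $\tilde A_K^{-1}A_K$ are tight. If $\ell\to\infty$ and $\ell=o(r)$, then
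\[\frac1\ell H_\ell(Y_K|\A_K)\le\frac1rH_r(Y|\A_0)+o(1).\]
\end{lemma}
\begin{proof}
Let $W=[Y]_r$, and let $\hat Y$ be the point it determines. The tightness hypotheses also hold at $K+\ell$, whose law is close to that of $K$. We have
\[\Theta_K^{-1}(\hat Y)^{-1}Y_K=\tilde A_K^{-1}\delta_{-r}(O(1)),\qquad
\Theta_K^{-1}(y_{K+\ell})^{-1}Y_K=\tilde A_K^{-1}\tilde A_{K+\ell}(Y_{K+\ell}).\]
After applying $\delta_\ell$, both are tempered for the parameter $\ell$. By \eqref{locate}, $H_\ell(Y_K|W,\A_K)$ and $H_\ell(Y_K|\A_{K+\ell})$ are $o(\ell)$. Therefore
\[H_\ell(Y_K|\A_K)\le I(W;\A_{K+\ell}|\A_K)+o(\ell).\]
The mutual information equals $\frac1r\sum_{k<r}\big(H(W|\A_k)-H(W|\A_{k+\ell})\big)$, which is at most $\frac\ell rH(W|\A_0)$.
\end{proof}

To return from windows to the scale $r$, we use that every nondecreasing sequence $(b_k)$ satisfies
\begin{equation}\label{telescope}
b_r\le b_p+\frac rp\,\E(b_{K+p}-b_K).
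\end{equation}

\subsection{Central translations}

\begin{proposition}\label{central}
Let $Z\in V$ be tight, let $\xi$ be $\A$-measurable, and let $(\A,Z)$ be independent of the past. If $H_r(X+Z|\A)\le r\kappa+o(r)$, then $H_r(Z|\A)=o(r)$.
\end{proposition}
\begin{proof}
By \eqref{fano} we may replace $Z$ by $0$ when $|Z|>r$.

\emph{Step 1: repeated sums.} Let $Z_1,Z_2,\dots$ be conditionally independent copies of $Z$ given $(\A,\G_\infty)$, and let $W_q=Z_1+\dots+Z_q$. For fixed $q$, conditionally on $\A$ and up to errors $o(r)$,
\begin{align*}
H_r(X+W_{q+1})-H_r(X+W_q)&=I(Z_{q+1};[X+W_{q+1}]_r)\\
&\le I(Z_{q+1};[X+Z_{q+1}]_r,W_q)\\
&=H_r(X+Z)-H_r(X).
\end{align*}
By \eqref{base} and induction, $H_r(X+W_q|\A)\le r\kappa+o(r)$. This remains true if $q=q(r)\le r$ tends to infinity slowly enough. We fix such a choice.

\emph{Step 2: small variance.} Let $B_k(z)$ be the product of dyadic intervals containing $z\in V$ whose side in direction $\alpha$ is the largest power of $2$ not exceeding $q^{-1/2}e^{-\tau^*_\alpha(k)}$. Let $\A_k$ be generated by $\A$, $\G_k$ and the boxes $B_k(Z_a)$, $a\le q$. These $\sigma$-algebras increase. Given $\A_k$, the vectors
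\[\zeta_{a,k}=q^{1/2}A_k^{-1}\big(Z_a-\E[Z_a|\A_k]\big)\]
are independent, centered and bounded by $1$. Together with $\A_k$, they are independent of the past of $\sigma^{-k}\om$.

Apply lemma \ref{window} to $Y=X+W_q$ and $\Theta_k(y)=\Psi_k(y)+\E[W_q|\A_k]$, for which
\[Y_k=X^k+q^{-1/2}\sum_{a\le q}\zeta_{a,k}.\]
Let $\Sigma$ be the covariance, given $\A_K$, of the normalized sum at $k=K$. By the central limit theorem for bounded arrays, this sum can be coupled within $o(1)$ with a vector $\Gamma$ that is conditionally centered Gaussian of covariance $\Sigma$. We make the coupling independent of the past of $\sigma^{-K}\om$. If $\ell\to\infty$ slowly enough, the error remains $o(1)$ after applying $\delta_\ell$, and so
\[H_\ell(X^K+\Gamma|\A_K)\le\ell\kappa+o(\ell).\]

Fix $\e>0$. Let $v$ be a top eigenvector of $\Sigma$ of length $\|\Sigma\|^{1/2}$ if $\|\Sigma\|\ge\e$, and let $v=0$ otherwise. Write $\Gamma=sv+\Gamma'$, with $s$ standard Gaussian and independent of $(\A_K,\Gamma')$. Conditioning on $\Gamma'$ and applying lemma \ref{segment} to $\sigma^{-K}\om$ gives $\PP(\|\Sigma\|\ge\e)\to0$. Since $\Sigma$ is bounded, it follows that $\E\|\zeta_{1,K}\|^2=\E\operatorname{tr}\Sigma\to0$.

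\emph{Step 3: small entropy.} Let $b_k=H(B_k(Z_1)|\A,\G_\infty)$ and fix $p$. The point $\E[Z_1|\A_K]$ is determined by $\A$, $\G_K$ and $B_K(Z_1)$. Since $\zeta_{1,K}=o(1)$ and $\tau^*(K+p)-\tau(K)$ is tight, with probability $1-o(1)$ the box $B_{K+p}(Z_1)$ is one of the $3^{\#\Pi}$ boxes around this point. The logarithm of the number of boxes of level $K+p$ in a box of level $K$ is uniformly integrable, by the first moment assumption. So \eqref{fano} gives
\[\E(b_{K+p}-b_K)\le\log(2\cdot3^{\#\Pi})+o(1).\]
As $b_p=O(\log r)$ and $p$ is arbitrary, \eqref{telescope} yields $b_r=o(r)$. The sides of $B_r$ are $e^{-r\la_\alpha+o(r)}$. Hence $H_r(Z|\A)=H_r(Z|\A,\G_\infty)=o(r)$.
\end{proof}

\subsection{Linearization}

For $\alpha=(i,j)$, let $P_\alpha\subset G$ be the group of matrices that preserve $F_i$ and $F_{j+1}$ and act as a scalar on $F_i/F_{j+1}$; here $F_{d+1}=0$. Embed the manifold $P_\alpha\backslash G$ smoothly in a Euclidean space. Taking the submatrix with indices in $[i,j]$ is a homomorphism on $U$.

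\begin{lemma}\label{linear}
For $\phi\in G$ and a flag $y$ with $\phi y\in Uo$, the $[i,j]$ submatrix of $\pi(\phi y)$ is a smooth function of $(P_\alpha\phi,y)$. If $u=\pi(\phi y)$ and $w$ is traceless, then
\[\frac d{ds}\Big|_{s=0}\big(u^{-1}\pi(e^{sw}\phi y)\big)_\alpha=(u^{-1}wu)_\alpha .\]
The right side vanishes for all $u\in U$ only if $w$ is in the Lie algebra of $P_\alpha$.
\end{lemma}
\begin{proof}
Column $p$ of $\pi(y)$ is the normalized generator of the line $y_p\cap F_p$. For $i\le p\le j$, its class modulo $F_{j+1}$ is unchanged when $y$ is moved by $P_\alpha$. This proves the first claim. The formula follows from $u^{-1}\pi(e^{sw}uo)=\pi(e^{su^{-1}wu}o)$.

Let $(e_p)$ be the standard basis of $\R^d$. We have $(u^{-1}wu)_\alpha=f(we)$, with $e=ue_i$ and $f=e_j^*u^{-1}$. Any $e\in e_i+F_{i+1}$ occurs together with any form $f$ that vanishes on $\R e+F_{j+1}$ and has $f(e_j)=1$. Indeed, take $ue_i=e$, $ue_j=e_j$, and $ue_p=e_p-f(e_p)e_j$ for the other $p$.

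So vanishing for all $u$ forces $we\in\R e+F_{j+1}$ for all $e\in F_i\setminus F_{i+1}$. The two linear maps $w,\id:F_i\to\R^d/F_{j+1}$ are thus proportional at every such $e$, and the second has rank at least two. Hence $(w-s\id)F_i\subset F_{j+1}$ for a single scalar $s$, as required.
\end{proof}

\begin{proposition}\label{family}
Let $\phi$ be a random element of a fixed compact set $\mathcal K\subset G$, with $\phi\xi=F$, and let $(\A,\phi)$ be independent of the past. If $H_r(\pi(\phi x)|\A)\le r\kappa+o(r)$, then for each $\alpha=(i,j)\in\Pi$,
\[H\big(\cube{\xi_{i+1}}_{r\la_\alpha}\,\big|\,\A\big)=o(r).\]
\end{proposition}
\begin{proof}
\emph{Step 1: test flags.} Fix $\e>0$ and let $p=d^2$. Let $\mathcal O$ be the open set of tuples $(\psi,y^{[1]},\dots,y^{[p]})$, with all $\psi y^{[a]}\in Uo$, such that for every $\alpha\in\Pi$ the map
\begin{equation}\label{test}
P_\alpha\psi'\mapsto\Big(\big(\pi(\psi y^{[a]})^{-1}\pi(\psi'y^{[a]})\big)_\alpha\Big)_{a\le p}
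\end{equation}
is an immersion at $P_\alpha\psi$. For every $\psi$, the section of $\mathcal O$ at $\psi$ has full $\nu^p$-measure. Indeed, by lemma \ref{linear}, each new flag almost surely lowers the dimension of the kernel of the differential, until that kernel is zero.

Let $x^{[1]},\dots,x^{[p]}$ be the flags obtained from $x$ by resampling $g_{-1},\dots,g_{-L}$ independently $p$ times. Since $x$ is a function of the past, their joint law tends to $\nu^p$ as $L\to\infty$. By compactness of $\mathcal K$, we can fix $L$ and a compact $\mathcal O'\subset\mathcal O$ such that
\begin{equation}\label{goodtests}
\PP\big((\psi,x^{[1]},\dots,x^{[p]})\in\mathcal O'\big)>1-\e\qquad\text{for all }\psi\in\mathcal K.
\end{equation}
On $\mathcal O'$, the maps \eqref{test} are uniformly bilipschitz on balls of a fixed radius around $P_\alpha\psi$.

\emph{Step 2: a filtration.} For $\beta=(i,j)$ and $k>L$, let $t_\beta(k)$ be the logarithm of the ratio of the $i$-th and $j$-th singular values of $g_{-L-1}\cdots g_{-k}$. For $k\le L$ let $t_\beta(k)=0$. Then almost surely
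\begin{equation}\label{cartan}
\sup_k|t_\beta(k)-\tau_\beta(k)|<\infty.
\end{equation}
Indeed, the product of the first $i$ diagonal entries of $a_k$ has modulus $\|f\circ\wedge^ig^{(k)}\|$, where $f$ is a unit $i$-form annihilating $\xi_{i+1}$. This is comparable to $\|\wedge^ig^{(k)}\|$ because $f$ does not vanish on $\wedge^ix_i$. Removing the first $L$ matrices changes the singular values by factors bounded in $k$.

For each $\alpha\in\Pi$, take the dyadic cube containing $P_\alpha\phi$ whose side is the largest power of $2$ not exceeding $e^{-t_\alpha^*(k)}$. Let $B_k$ be the list of these cubes, and let $\A_k$ be generated by $\A$, $\G_k$ and $B_k$.

Sample $\phi_k$ from the law of $\phi$ given $\A$, conditioned on lying in the cubes $B_k$. We do this with an independent uniform variable, which we then add to $\A$; this affects neither the hypothesis nor the conclusion. Now $\phi_k$ is $\A_k$-measurable. It has the law of $\phi$ and is independent of the past. None of $t$, $B_k$, $\phi_k$ involves $g_{-1},\dots,g_{-L}$.

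\emph{Step 3: reduction to a central translation.} Mark with a tilde the objects built from the flag $\tilde\xi=\phi_k^{-1}F$ and the original past. This pair has the same law as $\xi$ and the past. The lower triangular matrix $\phi_kg^{(k)}\rho(\tilde\xi^k)$ induces an $\A_k$-measurable map $\Theta_k$ of $\bar U$, with $\pi(\phi_kx)=\Theta_k(\tilde X^k)$. By \eqref{cartan} for $\tilde\xi$, the linear part of $\Theta_K$ multiplies the entry $\beta$ by $\pm e^{-t_\beta(K)+O(1)}$.

Let $Y=\pi(\phi x)$. It is tight, and so is $\pi(\phi_Kx)$, even as elements of $U$. Put $D(y)=\pi(\phi_Ky)^{-1}\pi(\phi y)$. Choose a $\G_K$-measurable flag $\hat x$ at distance $o(1)$ from $x$. For $\beta\le\alpha\in\Pi$, lemma \ref{linear} shows that $D(y)_\beta$ is a smooth function of $(P_\alpha\phi_K,P_\alpha\phi,y)$, which vanishes when the first two arguments agree. These arguments are at distance $O(e^{-t_\alpha(K)})$. Thus
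\[D(x)_\beta=O(e^{-t_\alpha(K)}),\qquad D(x)_\alpha-D(\hat x)_\alpha=o(e^{-t_\alpha(K)}).\]
Every root outside $S\cup\Pi$ is some $\beta<\alpha\in\Pi$, and then $t_\alpha(K)-t_\beta(K)\to\infty$. Consequently
\[\Theta_K^{-1}(Y)=\tilde X^K+Z+o(1),\]
where $Z\in V$ is tight and is obtained from $(D(\hat x)_\alpha)_{\alpha\in\Pi}$ by the inverse of the linear part of $\Theta_K$.

The pair $(\A_K,Z)$ is independent of $g_{-K-1},g_{-K-2},\dots$, and $\tilde\xi^K$ is $\A_K$-measurable with law $\nu'$. Let $\ell\to\infty$ so slowly that the errors $o(1)$ above remain $o(1)$ after applying $\delta_\ell$. Lemma \ref{window} gives $H_\ell(\tilde X^K+Z|\A_K)\le\ell\kappa+o(\ell)$. By proposition \ref{central}, $H_\ell(Z|\A_K)=o(\ell)$. In terms of $z(y)=(e^{t_\alpha(K)}D(y)_\alpha)_{\alpha\in\Pi}\in V$, this implies
\[H_\ell\big(z(x)\,\big|\,\A,B_K,\G_\infty\big)=o(\ell).\]

\emph{Step 4: conclusion.} Let $\C$ be generated by $\A$, $B_K$, the past and the resampled matrices. By the last sentence of step 2, the estimate just obtained holds for each test flag: $H_\ell(z(x^{[a]})|\C)=o(\ell)$.

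The matrix $\phi_K$ is independent of the test flags. By \eqref{goodtests}, with probability at least $1-\e-o(1)$, the cells $[z(x^{[a]})]_\ell$ and $\C$ locate each $P_\alpha\phi$ within $O(e^{-t_\alpha(K)-\ell\la_\alpha})$. Since $t_\alpha^*(K+\ell)=t_\alpha(K)+\ell\la_\alpha+o(\ell)$, this leaves $e^{o(\ell)}$ possibilities for $B_{K+\ell}$.

In all cases, the logarithm of the number of possibilities given $\C$ is at most a constant times $1+\sum_{K<k\le K+\ell}\log\|g_{-k}\|$. Divided by $\ell$, this converges in $L^1$ to a constant. So \eqref{fano} gives
\[H(B_{K+\ell}|\C)\le C\e\ell+o(\ell),\]
with $C$ independent of $\e$ and $L$. The resampled matrices are independent of the other variables here and can be dropped. By \eqref{telescope}, $H(B_r|\A,\G_\infty)\le C\e r+o(r)$.

Finally, $\xi_{i+1}=\phi^{-1}F_{i+1}$ is a smooth function of $P_\alpha\phi$, so $B_r$ locates it within $e^{-r\la_\alpha+o(r)}$. The pair $(\A,\xi)$ is independent of the past and $\e$ is arbitrary, so the proposition follows.
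\end{proof}

\section{Proof of Proposition \ref{normal}}\label{recover}

Fix $\alpha=(i,j)\in\Pi$. Write $\eta=\xi_{i+1}$, a proper nonzero subspace, and $g=g^{(n)}$. Fix $C_0>0$ such that the event $\mathcal E=\{\|g\|,\|g^{-1}\|\le e^{C_0n}\}$ has probability $1-o(1)$.

The complement of $\mathcal E$ contributes only $o(n)$ to entropies of $\cube g_{Cn}$. To see this, condition on $\lceil\log\|g\|\rceil$, which has entropy $O(\log n)$, and use \eqref{fano} and the uniform integrability of $\frac1n\log\|g\|$.

\subsection{Entropy of the image of a subspace}

\begin{lemma}\label{image}
For every $C>0$, $H(\cube{g^{-1}\eta}_{Cn}\mid\xi)\le n\kappa+o(n)$.
\end{lemma}
\begin{proof}
On $\mathcal E$, we discretize $\Psi_n$. Choose a positive diagonal $\bar a\in G$ whose entries have integer logarithms and are within a bounded factor of the moduli of the entries of $a_n$. Let $\bar A$ be conjugation by $\bar a$. Let $\bar u\in\bar U$ be the image under $\bar A$ of an integer point, chosen so that $\bar A^{-1}(\bar u^{-1}u_n)$ is in the unit cube. Put $W=(\bar a,\bar u)$ and $\bar\Psi(y)=\bar u\bar A(y)$. The map $\bar\Psi^{-1}\Psi_n$ of $\bar U$ is induced by a lower triangular matrix $b$ lying in a fixed compact set. Outside $\mathcal E$, let $W$ be an extra symbol and let $b=\id$.

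Set $\phi=b\rho(\xi^n)^{-1}$ and $Y=\pi(\phi x^n)$. Then $\phi\xi^n=F$, and $Y=\bar\Psi^{-1}(X)$ on $\mathcal E$.

The variable $W$ takes $e^{O(n)}$ values, $\bar a$ takes $n^{O(1)}$ values, and $\delta_n(\bar u^{-1}X)$ is tempered. By \eqref{fano}, each of $W$ and $[X]_n$ has entropy $o(n)$ given the other. Likewise, if $r$ is a fixed multiple of $n$, the pair $(W,[Y]_r)$ has entropy $o(n)$ given $[X]_{n+r}$. Hence \eqref{base} gives
\[H(W|\xi)=n\kappa+o(n),\qquad H_r(Y|W,\xi)\le r\kappa+o(r).\]

The triple $(W,\xi,\phi)$ is independent of the past of $\sigma^{-n}\om$. Proposition \ref{family}, applied to $\sigma^{-n}\om$, shows that $\cube{g^{-1}\eta}_{r\la_\alpha}$ has entropy $o(n)$ given $(W,\xi)$. Since $r/n$ can be taken arbitrarily large, the lemma follows.
\end{proof}

\subsection{Non-concentration}

For a nonzero traceless matrix $w$, let $q(w,\eta)$ be the norm of the map $\eta\to\R^d/\eta$ induced by $w/\|w\|$. It is $2$-Lipschitz in $\eta$, for the operator norm distance between orthogonal projections. For $a\in G$ it satisfies
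\[q(awa^{-1},a\eta)\le(\|a\|\|a^{-1}\|)^2q(w,\eta).\]
The next lemma replaces Guivarc'h's regularity theorem \cite{gu}, which needs an exponential moment.

\begin{lemma}\label{frostman}
There are $b>0$ and events $\Omega_m$, depending on the future, such that $\PP(\Omega_m)\to1$ and $\PP(\Omega_m\cap\{q(w,\eta)\le e^{-bm}\})\le2^{-m}$ for all $w$ and $m$.
\end{lemma}
\begin{proof}
The subspaces preserved by $w$ form a proper algebraic set. By compactness there is $\theta>0$ with $\PP(q(w,\eta)\le3\theta)\le1/40$ for all $w$. Choose $L$ and a function $\hat\eta$ of $g_0,\dots,g_{L-1}$ such that $\PP(\dist(\eta,\hat\eta)>\theta/2)\le1/40$. Then $\PP(q(w,\hat\eta)\le2\theta)\le1/20$ for all $w$.

Let $\Omega_m$ be the event that $\prod_{0\le k<mL}(\|g_k\|\|g_k^{-1}\|)^2\le\theta e^{bm}$ and that $\dist(\eta,\hat\eta)\circ\sigma^{lL}\le\theta/2$ for at least half of the indices $l<m$. For large $b$, the ergodic theorem gives $\PP(\Omega_m)\to1$.

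Let $w_l$ be the conjugate of $w$ by $g_{lL-1}\cdots g_0$. On the event in the statement, $q(w_l,\hat\eta\circ\sigma^{lL})\le2\theta$ for at least half of the indices $l<m$. Each of these inequalities has probability at most $1/20$ given the preceding blocks of matrices. So the event has probability at most $2^m20^{-m/2}\le2^{-m}$.
\end{proof}

\subsection{Recovering the matrix}

Let $g',g''\in G$ satisfy the norm bounds defining $\mathcal E$, with $g'\ne\pm g''$. Let $w$ be the traceless part of $g'g''^{-1}$. As this product has determinant one, it is within $2\|w\|$ of $\pm\id$. The map $\eta\to\R^d/\eta$ that it induces has norm at most $\|g'\|\|g''^{-1}\|\dist(g'^{-1}\eta,g''^{-1}\eta)$. Therefore
\begin{equation}\label{separate}
q(w,\eta)\,\min_\pm\|g'\pm g''\|\le2e^{3C_0n}\dist(g'^{-1}\eta,g''^{-1}\eta).
\end{equation}

Take $p=d^2$ independent copies $\eta^{[a]}$ of $\eta$, independent of $g$. Each one almost surely lowers the dimension of the space of traceless matrices preserving the previous ones, until that space is zero. So $\min_w\max_aq(w,\eta^{[a]})>0$ almost surely. By \eqref{separate}, with probability $1-o(1)$, the $\eta^{[a]}$ and the cubes $\cube{g^{-1}\eta^{[a]}}_{(C+4C_0)n}$ leave boundedly many possibilities for $\cube g_{Cn}$. Lemma \ref{image} then gives
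\begin{equation}\label{crude}
H(\cube g_{Cn})\le pn\kappa+o(n)\qquad\text{for every }C.
\end{equation}

We now remove the factor $p$. Fix $C$ and $\e>0$. Put
\[C_1=(p\kappa+1)/\e,\qquad m=\lceil2C_1n\rceil,\qquad C_2=C+2bC_1+6C_0.\]
Consider the values of $\cube g_{C_2n}$ of probability at least $e^{-C_1n}$. In each of these cubes choose a matrix of $G$ satisfying the norm bounds, if there is one. This gives a set $\Gamma$ with at most $e^{C_1n}$ elements. By \eqref{crude} and Markov's inequality, with probability at least $1-\e-o(1)$ the matrix $g$ lies in the cube of some $\bar g\in\Gamma$.

Call $g'\in\Gamma$ a \emph{candidate} if $g'^{-1}\eta$ is within $e^{(2C_0-C_2)n}$ of the cube $\cube{g^{-1}\eta}_{C_2n}$. The set of candidates is determined by this cube and $\xi$, and it contains $\bar g$ when $n$ is large.

The matrix $\bar g$ is independent of the future, and $e^{C_1n}2^{-m}\to0$. By lemma \ref{frostman}, outside an event of probability $o(1)$, we have $q(w,\eta)>e^{-bm}$ for the traceless parts $w$ of all $g'\bar g^{-1}$ with $g'\in\Gamma\setminus\{\pm\bar g\}$. By \eqref{separate}, every candidate is then within $e^{-Cn}$ of $\pm\bar g$. So any candidate leaves boundedly many possibilities for $\cube g_{Cn}$.

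By \eqref{fano} and lemma \ref{image},
\[H(\cube g_{Cn})=H(\cube g_{Cn}\mid\xi)\le n\kappa+d^2(C+C_0)\e n+o(n).\]
Letting $\e\to0$ and then $C\to\infty$ gives $h(\mu)\le\kappa$. \qed

\section{Entropy and dimension formulas}\label{final}

\subsection{Proof of theorem \ref{entropy}}

We know that $\kappa(S)\le\Lambda(S)$, and $\kappa(S)\le h(\mu)$ by corollary \ref{upper}. Call a closed set \emph{bad} if both inequalities are strict, and suppose that bad sets exist. Among them keep those whose core has the most elements. Among these keep those of least entropy. Among these choose $S$ with the fewest elements.

A closed set containing $S$ and having a strictly larger core is not bad, and its entropy is at most $\kappa(S)<h(\mu)$. It is therefore full.

If $S$ is an ideal, proposition \ref{normal} gives $\kappa(S)\ge h(\mu)$, a contradiction. Otherwise proposition \ref{nonnormal} applies. In case (1), the set $S\cup\{\beta\}$ is bad, its core contains that of $S$, and its entropy is smaller. In case (2), the set $S^-$ is bad, has the same core and entropy as $S$, and has fewer elements. Both contradict the choice of $S$. \qed

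\subsection{Proof of theorem \ref{lyap}}

The formula for $\kappa(\mu,\nu_Q)$ is theorem \ref{entropy} for $S=\Phi\setminus\Phi_Q$. The same theorem gives $\kappa(S^t)=\min\{h(\mu),\la_{\alpha_1}+\dots+\la_{\alpha_t}\}$. So the terms of the sum in theorem \ref{add} are obtained by spending the entropy $h(\mu)$ on the roots in increasing order of exponent, with each term capped at $1$. This choice attains the maximum defining $\mathcal D_Q(h(\mu))$. Hence
\[\dim\nu_Q=\mathcal D_Q(h(\mu))=\mathcal D_Q(\kappa(\mu,\nu_Q)).\]

Replacing $\mu$ by the law of $g^{-1}$ permutes the numbers $\la_\alpha$. It does not change $h$, because inversion is $e^{2C_0n}$-Lipschitz on the matrices satisfying the bounds of $\mathcal E$. Thus $\dim\nu'=\dim\nu$ and $\dim M=2\dim\nu$. \qed

\subsection{Proof of corollary \ref{rw}}

Clearly $h(\mu)\le h_{\rm RW}(\mu)$. Under exponential separation, $\cube{g^{(n)}}_{Cn}$ determines $g^{(n)}$ for some $C$ and infinitely many $n$, so equality holds.

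In a discrete subgroup, the same cube determines $g^{(n)}$ on $\mathcal E$ when $C>C_0$ and $n$ is large. The number of elements of the subgroup of norm at most $R$ is bounded by a polynomial in $R$. So the complement of $\mathcal E$ contributes $o(n)$ to $H(g^{(n)})$, as at the start of section \ref{recover}. Again $h(\mu)=h_{\rm RW}(\mu)$, and theorem \ref{lyap} applies. \qed

\end{document}
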